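\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\bull{\vrule height .9ex width .8ex depth -.1ex}
\newenvironment{proof}{\smallbreak \noindent {\bf Proof.~}}
              {\unskip\nobreak\hfill\hskip 2em \bull\par\medbreak}
\newenvironment{proofof}[1]{\medbreak\noindent{\bf Proof of~#1.~}}
              {\unskip\nobreak\hfill\hskip 2em \bull\par\medbreak}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\dT{\partial\mathcal{T}}
\def\hG{\widehat{G}}
\def\hK{\widehat{K}}
\def\oG{\overline{G}}
\def\ga{\gamma}
\def\la{\lambda}
\def\La{\Lambda}
\def\Om{\Omega}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\title{Minimal sets and invariant measures\\ in the space of Schreier graphs\\ of a branch group}
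\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We classify the minimal sets and the ergodic measures for the action of the
Grigorchuk group on the space of all its marked Schreier graphs.  Every orbit
closure is uniquely ergodic, and every minimal set is an almost one-to-one
extension of a profinite action.  The classification of minimal sets holds for
all finitely generated branch groups.  For the classification of measures we
give a necessary and sufficient condition, and a branch group that violates it.
\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the action of the Grigorchuk group $\cG$, and of
other branch groups, on the entire space of marked Schreier graphs.  Our aim is
to find all minimal sets and all invariant measures of this action.

Let $G$ be a group with a finite symmetric generating set $S$.  It acts on the
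compact space $\Sch(G,S)$ of its marked Schreier graphs by moving the marked
vertex.  Taking the stabilizer of that vertex identifies this action with the
action by conjugation on the space of subgroups $\Sub(G)\subset\{0,1\}^G$
\cite[Proposition 5.5]{V}, and we make no distinction between the two.  Minimal
sets are known as uniformly recurrent subgroups \cite{GW}, and invariant
measures as invariant random subgroups \cite{AGV}.  All our measures are Borel
probability measures.

Vorobets \cite{V} studied the Schreier graphs of the action of $\cG$ on the
boundary $\dT$ of the binary rooted tree.  He proved that their limit points
form a minimal, uniquely ergodic set $\Om$, which is an extension of $\dT$,
one-to-one outside a countable set.  Later work relates $\Om$ to a substitution
subshift \cite{GLN} and treats the boundary actions of other groups
\cite{NP,GL}.  However, $\Om$ is a small part of the space.  A weakly branch
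group has a continuum of ergodic measures (Bencs and T\'oth \cite{BT}) and a
continuum of minimal sets (Le Boudec and Matte Bon \cite{LM}).

The strongest results known to us on arbitrary measures and minimal sets are
due to Zheng \cite{Z} and to Le Boudec and Matte Bon \cite{LM}, respectively.
They say that the subgroups involved contain derived subgroups of rigid
stabilizers near every point that they move (Theorem \ref{known} below).  This
is a lower bound, and it does not determine the subgroups.  For $\cG$ there
remains an invariant random subgroup of an infinite locally finite group, and
Zheng asks in the introduction of \cite{Z} whether a complete classification is
possible (see also \cite[Problem 8]{BT}).  Building on these two theorems, we
give one.

Choose normal subgroups $K_1\supset K_2\supset\dots$ of finite index in $G$ so
that every subgroup of finite index contains one of them.  For $\cG$ one can
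take the level stabilizers.  Given any subgroup $H$, let
$$
H_n=\bigcap_{k\in K_n}kHk^{-1},\qquad H^o=\bigcup_{n\ge1}H_n.
$$
We call $H$ {\em tame\/} if $H=H^o$.  Two tame subgroups $H$ and $L$ are in the
same {\em class\/} if $H_n$ is conjugate to $L_n$ for every $n$.  For the groups
considered below, the class $Y$ of $L$ is the inverse limit of the finite
conjugacy classes of the groups $L_n$.  Thus $G$ has a minimal profinite action
on $Y$, with a unique invariant measure $m_Y$.  We write $\nu_Y$ for $m_Y$
regarded as a measure on $\Sub(G)$.

For a vertex $v$ of the tree, $[v]\subset\dT$ is the cylinder of paths through
$v$, and $R(v)$ is the group of elements acting trivially outside $[v]$.  A
prime denotes the derived subgroup.

\begin{theorem}\label{main1}
The action of the Grigorchuk group on $\Sch(\cG,\{a,b,c,d\})=\Sub(\cG)$ has the
following properties.
\begin{itemize}
\item[(i)]
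The orbit closure of any subgroup $H$ carries exactly one invariant measure and
contains exactly one minimal set.  These are $\nu_Y$ and its support $\Om_Y$,
where $Y$ is the class of $H^o$.
\item[(ii)]
Two subgroups $H$ and $L$ give the same measure, or the same minimal set, if and
only if $H_n$ is conjugate to $L_n$ for all $n$.  So classes, ergodic measures,
and minimal sets are in one-to-one correspondence.
\item[(iii)]
The mapping $H\mapsto H^o$ makes $\Om_Y$ a continuous extension of $Y$.  It is
one-to-one over a residual set of full measure.  In particular, every ergodic
measure yields an action isomorphic to a profinite one.
\item[(iv)]
A subgroup $L$ is tame if and only if there is a family of disjoint cylinders
$[v_i]$ such that $L$ contains every $R(v_i)'$ and each element of $L$ is
supported in finitely many of the $[v_i]$.
\item[(v)]
The averages of a continuous function along a left F\o lner sequence converge
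uniformly on the whole space.
\end{itemize}
\end{theorem}

The set $\Om$ of \cite{V} corresponds to a single class, which consists of the
neighborhood stabilizers of points of $\dT$.

The next theorem determines how far the classification extends.  Call a closed
set $C\subset\dT$ {\em typical\/} if every element of $G$ that fixes $C$
pointwise also fixes a neighborhood of $C$ pointwise.  Let $\hG$ be the
profinite completion of $G$, with the Haar measure $\la$.

\begin{theorem}\label{main2}
Let $G$ be any finitely generated branch group, or the Basilica group.
\begin{itemize}
\item[(i)]
The orbit closure of any $H\in\Sub(G)$ contains exactly one minimal set $\Om_Y$,
which depends only on the class $Y$ of $H^o$.  The correspondence
$Y\mapsto\Om_Y$ between classes and minimal sets is bijective.  The mapping
$H\mapsto H^o$ makes $\Om_Y$ a continuous extension of $Y$, one-to-one over a
residual set.
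\item[(ii)]
The following are equivalent:
\begin{itemize}
\item[(a)] for every closed $C\subset\dT$, the set $xC$ is typical for almost
all $x\in\hG$;
\item[(b)] the ergodic measures on $\Sub(G)$ are exactly the measures $\nu_Y$;
\item[(c)] every orbit closure carries exactly one invariant measure;
\item[(d)] taking the support is a bijection from ergodic measures to minimal
sets.
\end{itemize}
\item[(iii)]
These conditions hold if the fixed point set in $\dT$ of each element of $G$ has
countable boundary.  They also hold if $G$ is a self-replicating branch group of
finite-state automorphisms.
\item[(iv)]
Under these conditions every invariant measure is co-sofic, that is, a weak
limit of invariant measures concentrated on subgroups of finite index.
\end{itemize}
\end{theorem}

The first case of (iii) includes the Basilica group and all branch groups
generated by finitely many bounded automata.  Statement (iv) was proved in
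\cite{Z} for just infinite branch groups under assumptions of contraction and
bounded activity.  For an amenable group it implies stability in permutations
\cite[Theorem 1.3]{BLT}.  In particular, the Basilica group, which is amenable
\cite{BV}, is stable in permutations.

One might expect the conditions in (ii) to hold for every finitely generated
branch group.  This is false, already for the direct analog of $\Om$.

\begin{theorem}\label{main3}
There is a finitely generated just infinite branch group $G$, acting on the
$5$-regular rooted tree, such that
\begin{itemize}
\item[(i)]
the minimal set in the closure of $\{\St(\xi)\mid\xi\in\dT\}$ carries a
continuum of ergodic measures;
\item[(ii)]
some ergodic measure on $\Sub(G)$ has non-minimal support.
\end{itemize}
\end{theorem}

We proceed from the general to the particular.  Section \ref{tame} turns the
tame subgroups into a compact $\hG$-space that is a factor of $\Sub(G)$.  In
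Section \ref{branch} we introduce a family of weakly branch groups and find when
this factor loses no information.  Sections \ref{min} and \ref{meas} classify
minimal sets and measures for that family.  Section \ref{typ} gives sufficient
conditions for (a), and Section \ref{counter} contains the counterexample.
Theorems \ref{main1} and \ref{main2} are deduced in Section \ref{grig}.

\section{Space of tame subgroups}\label{tame}

A subgroup of $G$ is {\em almost normal\/} if its normalizer has finite index.
Throughout this section we assume that {\em every almost normal subgroup of $G$
is finitely generated}.  Let $\hK_n$ be the kernel of the projection
$\hG\to G/K_n$.  For $x\in\hG$ we denote by $x_n$ any element of $G$ with the
same image in $G/K_n$.

The group $H_n$ is the largest subgroup of $H$ normalized by $K_n$.  Hence for
$j\ge n$ and $g\in G$ we have
$$
H_n\subset H_j,\qquad (H_j)_n=(H^o)_n=H_n,\qquad (gHg^{-1})_n=gH_ng^{-1}.
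$$
So $H^o$ is a tame subgroup, namely, the union of all almost normal subgroups of
$G$ contained in $H$.  This approximation of $H$ from inside may be compared with
the approximation from outside by the profinite closure, studied in \cite{FL}.

Let $\Tame(G)$ be the set of tame subgroups, with the weakest topology in which
all mappings $L\mapsto L_n\in\Sub(G)$ are continuous.  In general this is not
the topology induced from $\Sub(G)$.  Define $\pi:\Sub(G)\to\Tame(G)$ by
$\pi(H)=H^o$, and let $\iota:\Tame(G)\to\Sub(G)$ be the inclusion.  Both mappings
commute with conjugation, and $\pi\iota$ is the identity.

\begin{lemma}\label{tame1}
The mapping $\pi$ is continuous, and $\Tame(G)$ is compact and metrizable.  For
any $g\in G$ the set $\{L\mid g\in L\}$ is open in $\Tame(G)$.  In particular,
$\iota$ is Borel measurable.
\end{lemma}

\begin{proof}
We have $g\in H_n$ if and only if $H$ contains the group generated by all
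$kgk^{-1}$, $k\in K_n$.  That group is almost normal, hence finitely generated.
So the condition on $H$ is clopen, and $\pi$ is continuous.  The space
$\Tame(G)$ is compact as the image of $\pi$.  It is metrizable since
$L\mapsto(L_n)$ embeds it into a countable power of $\Sub(G)$.  Finally,
$\{L\mid g\in L\}$ is the union of the open sets $\{L\mid g\in L_n\}$.
\end{proof}

\begin{lemma}\label{tame2}
Conjugation on $\Tame(G)$ extends to a continuous action of $\hG$ such that
$(x\cdot L)_n=x_nL_nx_n^{-1}$ for all $n$.  The orbits of this action are the
classes.
\end{lemma}

\begin{proof}
The group $M^{(n)}=x_nL_nx_n^{-1}$ is almost normal and does not depend on the
choice of $x_n$.  For $j\ge n$ we have $(M^{(j)})_n=x_jL_nx_j^{-1}=M^{(n)}$.
Thus the groups $M^{(n)}$ increase, and their union $M$ is tame.  Being finitely
generated, $M_n$ lies in $M^{(j)}$ for some $j\ge n$.  Therefore
$M_n=(M^{(j)})_n=M^{(n)}$.  We set $x\cdot L=M$.  The formula just proved shows
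that this is a continuous action extending conjugation, and that it preserves
classes.

If $L$ and $M$ are any two members of a class, then the sets
$\{x\in\hG\mid x_nL_nx_n^{-1}=M_n\}$ are closed, nonempty, and decreasing.  A
point $x$ of their intersection satisfies $x\cdot L=M$.
\end{proof}

Thus the class $Y$ of $L$ is a compact homogeneous space of $\hG$, and the sets
$\hK_n\cdot L$ form a base of neighborhoods of $L$ in $Y$.  The mapping
$M\mapsto(M_n)$ identifies $Y$ with the inverse limit of the conjugacy classes of
the groups $L_n$.  Since $G$ has dense image in $\hG$, it acts minimally on $Y$,
and every $G$-invariant measure on $\Tame(G)$ is $\hG$-invariant.  So the only
invariant measure on $Y$ is the image $m_Y$ of $\la$ under $x\mapsto x\cdot L$.
The orbit space $\Tame(G)/\hG$ is compact and metrizable, so an ergodic measure
on $\Tame(G)$ is concentrated on one class.  This is the argument applied in
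\cite{BT} to random closed subsets of $\dT$.

We conclude that the closed invariant sets $\pi^{-1}(Y)$ partition $\Sub(G)$.
Every orbit closure lies in one of them, and every ergodic measure is
concentrated on one of them.  The measure $\nu_Y=\iota_*m_Y$ is ergodic and
concentrated on $\pi^{-1}(Y)$.

\section{Weakly branch groups}\label{branch}

Let $\cT$ be an infinite, locally finite rooted tree, and let
$G\subset\Aut(\cT)$ be a finitely generated group transitive on each level.  For
an element or a subgroup $H$ of $G$, let $\Fix(H)$ be its set of fixed points in
$\dT$.  For a closed set $C\subset\dT$, let $\St(C)$ be its pointwise stabilizer
and $\St^o(C)$ be the group of elements fixing a neighborhood of $C$ pointwise.
So $C$ is typical when $\St(C)=\St^o(C)$.  For a clopen set $U$, let
$R(U)=\St(\dT\setminus U)$.

The group $G$ is {\em weakly branch\/} if all groups $R(v)=R([v])$ are
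nontrivial.  It is {\em branch\/} if, moreover, the product of the groups $R(v)$
over each level has finite index.  From now on $G$ is weakly branch.  Then $R(v)$
is not abelian, since an element moving a descendant $w$ of $v$ does not
centralize $R(w)$.  If $U$ is a union of cylinders of level $n$, put
$$
D_n(U)=\prod_{|v|=n,\ [v]\subset U}R(v)',\qquad D_n=D_n(\dT),
$$
where $|v|$ is the level of $v$.  These groups are almost normal and decrease as
$n$ grows.  The group $D_n$ is normal and nontrivial, so the closed invariant set
$\Fix(D_n)$ is empty.  Consequently $D_n(U)$ has no fixed point in $U$.

Call a subgroup $H$ {\em saturated\/} if every point outside $\Fix(H)$ lies in a
cylinder $[v]$ such that $R(v)'\subset H$.  By compactness, this means that for
every clopen $U$ disjoint from $\Fix(H)$ we have $D_n(U)\subset H$ for large $n$.
This is a Borel condition on $H$.

\begin{theorem}[\cite{LM,Z}]\label{known}
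Let $G$ be a countable weakly branch group.
\begin{itemize}
\item[(i)] Every subgroup that belongs to a minimal subset of $\Sub(G)$ is
saturated.
\item[(ii)] For any invariant measure on $\Sub(G)$, almost every subgroup is
saturated.
\end{itemize}
\end{theorem}

Statement (i) is part of the structure theorem for uniformly recurrent subgroups
in \cite[Section 5]{LM}.  Statement (ii) follows from \cite[Corollary 1.5]{Z} by
ergodic decomposition.  A special case of (i) is the classical fact that every
nontrivial normal subgroup contains some $D_n$.

We call a finitely generated weakly branch group {\em admissible\/} if all groups
$R(v)$ are finitely generated and all quotients $G/D_n$ are virtually polycyclic.
Theorem \ref{main2} will be proved for all admissible groups.

\begin{lemma}\label{branch1}
Finitely generated branch groups and the Basilica group are admissible.
\end{lemma}

\begin{proof}
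Let $R_n$ be the product of the groups $R(v)$ over the level $n$.  Each of these
groups is a quotient of $R_n$, and $R_n'=D_n$.  In a finitely generated branch
group $R_n$ has finite index.  So it is finitely generated, and $G/D_n$ is
virtually abelian.

The Basilica group $B$ is weakly branch, and its subgroup $R_n$ contains a normal
subgroup of $B$ isomorphic to $(B')^{2^n}$ \cite{GZ}.  By \cite[Section 4]{F},
the group $B'$ is finitely generated and every proper quotient of $B$ is
virtually nilpotent.  Hence $R_n$ is finitely generated and $B/D_n$ is virtually
polycyclic.
\end{proof}

Until the end of Section \ref{typ}, the group $G$ is assumed to be admissible.
The first part of the next proof is Francoeur's argument from
\cite[Theorem A.4]{CL}.

\begin{lemma}\label{branch2}
Every subgroup $M$ such that $D_n(U)\subset M\subset R(U)$ is finitely generated.
\end{lemma}

\begin{proof}
We first show that $D_n$ is finitely generated.  Take $g\in D_n$ moving a vertex
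$u$, and then $h\in R(u)'\subset D_n$ moving a descendant $v$ of $u$.  The
vertices $v,gv,hv$ are distinct.  Let $Q\subset D_n$ be generated by the elements
$\alpha_s=s\cdot gs^{-1}g^{-1}$ and $\beta_s=s\cdot hs^{-1}h^{-1}$, where $s$
runs over a finite generating set of $R(v)$.  We have $[\alpha_s,\beta_t]=[s,t]$,
and $\alpha_s$ conjugates $R(v)$ in the same way as $s$.  So $Q\cap R(v)$ is
normal in $R(v)$ and contains $R(v)'$.  Finitely many conjugates of $Q$ then
generate a subgroup of $D_n$ containing $D_{|v|}$.  As $D_n/D_{|v|}$ is virtually
polycyclic, $D_n$ is finitely generated.

It follows that every subgroup containing $D_n$ is finitely generated.  This
applies to $M\times D_n(\dT\setminus U)$, of which $M$ is a quotient.
\end{proof}

The group $\hG$ acts continuously and transitively on $\dT$.  Hence an open
subgroup of $\hG$ has finitely many orbits, all of them clopen.  For a closed set
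$C$, the sets $\hK_nC$ form a base of clopen neighborhoods of $C$.

\begin{lemma}\label{branch3}
An almost normal subgroup $N$ is saturated and finitely generated, and $\Fix(N)$
is clopen.
\end{lemma}

\begin{proof}
The closed set $\Fix(N)$ is invariant under some $K_j$, hence under $\hK_j$.  So
it is clopen.  Let $U$ be its complement.  The conjugacy class of $N$ is a finite
minimal set, so $N$ is saturated by Theorem \ref{known}.  Thus
$D_n(U)\subset N\subset R(U)$ for large $n$, and Lemma \ref{branch2} applies.
\end{proof}

In particular, the results of Section \ref{tame} hold for $G$.

\begin{lemma}\label{branch4}
Let $L$ be a tame subgroup, $C\subset\dT$ be a closed set, and $x\in\hG$.
\begin{itemize}
\item[(i)] $L$ is saturated, and $\Fix(x\cdot L)=x\Fix(L)$.
\item[(ii)] $\pi(\St(C))=\St^o(C)$, $\Fix(\St^o(C))=C$, and
$x\cdot\St^o(C)=\St^o(xC)$.
\end{itemize}
\end{lemma}

\begin{proof}
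The group $L$ is saturated as the union of the saturated groups $L_n$.  Since
$\Fix(L_n)$ is $\hK_n$-invariant, $\Fix(x_nL_nx_n^{-1})=x\Fix(L_n)$.  Intersecting
over $n$ gives (i).

Next, $\St(C)_n=\bigcap_{k\in K_n}\St(kC)=\St(\hK_nC)$.  The union of these groups
is $\St^o(C)$.  The same formula gives $\St(xC)_n=x_n\St(C)_nx_n^{-1}$, which
proves the last equality in (ii).  The middle one holds because $\St^o(C)$
contains $D_n(U)$ for every clopen $U$ disjoint from $C$ and large $n$.
\end{proof}

Call a subgroup $H$ {\em good\/} if it is saturated and $H\cap R(U)$ is almost
normal for every clopen $U$ disjoint from $\Fix(H)$.

\begin{proposition}\label{branch5}
\begin{itemize}
\item[(i)] Good subgroups form a residual subset of every minimal set, and a set
of full measure for every invariant measure.
\item[(ii)] If $H$ is good and $\Fix(H^o)$ is typical, then $H=H^o$.
\end{itemize}
\end{proposition}

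\begin{proof}
By Lemma \ref{branch2}, a saturated subgroup that is not good lies in a closed set
$$
E(U,M)=\{H\in\Sub(G)\mid H\cap R(U)=M\},
$$
where $U$ is clopen and $M$ is finitely generated but not almost normal.  There
are countably many such sets.  In view of Theorem \ref{known}, to prove (i) it
suffices to show that each of them is null for every invariant measure and nowhere
dense in every minimal set.

Choose $K=K_j$ preserving $U$.  Conjugation by $k\in K$ takes $E(U,M)$ to
$E(U,kMk^{-1})$.  As $M$ has infinitely many $K$-conjugates, $E(U,M)$ has
infinitely many disjoint translates.  So it is null.

Let $Z$ be a minimal set, and suppose that $H$ is an interior point of
$E(U,M)\cap Z$ in $Z$.  The finitely many $G$-translates of a $K$-minimal subset of
$Z$ are $K$-minimal, and their union is closed and invariant.  So they cover $Z$,
and the closure of the $K$-orbit of $H$ is $K$-minimal.  This closure is therefore
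covered by finitely many $K$-translates of $E(U,M)$.  But then the groups
$kHk^{-1}\cap R(U)=kMk^{-1}$, $k\in K$, are finite in number, a contradiction.

Now let $H$ be as in (ii).  Since $H$ is saturated, any point outside $\Fix(H)$ is
moved by an almost normal subgroup $D_n(U)\subset H$.  Hence $\Fix(H)=\Fix(H^o)$.
As this set is typical, each $h\in H$ lies in $R(U)$ for some clopen $U$ disjoint
from it.  Then $h\in H\cap R(U)\subset H^o$.
\end{proof}

\section{Minimal sets}\label{min}

Fix a class $Y$, and let $Y_0$ be the set of all $L\in Y$ such that $\Fix(L)$ is
typical.  This set is $G$-invariant.  The following lemma extends the results on
continuity of the stabilizer mapping in \cite{V,GW}.

\begin{lemma}\label{min1}
$Y_0$ is a dense $G_\delta$ subset of $Y$.  The mapping $\iota:Y\to\Sub(G)$ is
continuous at every point of $Y_0$.
\end{lemma}

\begin{proof}
For $g\in G$ let $B_g=\{L\in Y\mid\Fix(L)\subset\Fix(g)\}$.  By Lemma
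\ref{branch4}(i), this set is closed, and $L$ is an interior point of it exactly
when $g$ fixes $\hK_n\Fix(L)$ pointwise for some $n$.  The latter means that
$g\in\St^o(\Fix(L))$.  So $Y\setminus Y_0$ is the union of the boundaries of the
sets $B_g$, which are closed and nowhere dense.

Let $L\in Y_0$ and $g\in G$.  If $g\in L$, then $g$ belongs to all members of $Y$
close to $L$, by Lemma \ref{tame1}.  Suppose $g\notin L$.  We need an $n$ such that
$g\notin x\cdot L$ for all $x\in\hK_n$.  If $g$ moves a point $\xi\in\Fix(L)$, then
it moves the point $x\xi\in\Fix(x\cdot L)$ for all $x$ close to the identity, and
we are done.

Otherwise $g\in R(U)$ for a clopen $U$ disjoint from $\Fix(L)$, because $\Fix(L)$
is typical.  Since $L$ is saturated, the group $M=L\cap R(U)$ is finitely generated
by Lemma \ref{branch2}.  Choose $n$ so that $M\subset L_n$ and $K_n$ preserves $U$.
Then $M=L_j\cap R(U)$ for all $j\ge n$, and the case $j=n$ shows that $K_n$
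normalizes $M$.  For $x\in\hK_n$ and $j\ge n$ we have $x_j\in K_n$, so that
$$
(x\cdot L)_j\cap R(U)=x_j\bigl(L_j\cap R(U)\bigr)x_j^{-1}=M.
$$
As $g\in R(U)\setminus M$, we obtain $g\notin x\cdot L$.
\end{proof}

Let $\Om_Y$ be the closure of $\iota(Y_0)$ in $\Sub(G)$.  It is an invariant subset
of $\pi^{-1}(Y)$.

\begin{proposition}\label{min2}
$\Om_Y$ is the only minimal subset of $\pi^{-1}(Y)$.  It is mapped by $\pi$ onto
$Y$, and the only preimage in $\Om_Y$ of a subgroup $L\in Y_0$ is $L$ itself.
\end{proposition}

\begin{proof}
Suppose $H\in\Om_Y$ and $\pi(H)=L\in Y_0$.  Write $H=\lim\iota(L^{(j)})$ with
$L^{(j)}\in Y_0$.  Applying $\pi$, we get $L^{(j)}\to L$ in $Y$.  Then $H=\iota(L)$
by Lemma \ref{min1}.

Let $Z$ be any minimal subset of $\pi^{-1}(Y)$.  Since $Y$ is minimal, $\pi(Z)=Y$.
If $W$ is a nonempty clopen subset of $Z$, then finitely many translates of the
closed set $\pi(W)$ cover $Y$, so $\pi(W)$ has an interior point.  It follows that
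closed nowhere dense subsets of $Y$ have nowhere dense preimages in $Z$.  Thus
$Z\cap\pi^{-1}(Y_0)$ is residual in $Z$.  By Proposition \ref{branch5}, it contains
a good subgroup, and this subgroup belongs to $\iota(Y_0)$.  So $Z$ meets $\Om_Y$,
whence $Z\subset\Om_Y$.  Since $\pi(Z)=Y$, the first paragraph now implies that
$Z\supset\iota(Y_0)$.  Hence $Z=\Om_Y$.
\end{proof}

\section{Invariant measures}\label{meas}

In this section and the next, (a)--(d) are the conditions of Theorem
\ref{main2}(ii).

\begin{proposition}\label{meas1}
If (a) holds, then for every class $Y$ we have $m_Y(Y_0)=1$, the measure $\nu_Y$ is
the only invariant measure on $\pi^{-1}(Y)$, and its support is $\Om_Y$.
Consequently (b), (c), and (d) hold.
\end{proposition}

\begin{proof}
The equality $m_Y(Y_0)=1$ follows from (a) and Lemma \ref{branch4}(i).  So $\nu_Y$
is concentrated on the minimal set $\Om_Y$, which must be its support.  Let $\mu$
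be an invariant measure on $\pi^{-1}(Y)$.  Then $\pi_*\mu=m_Y$, so $\Fix(H^o)$ is
typical for $\mu$-almost all $H$.  By Proposition \ref{branch5}, $H=\iota\pi(H)$
almost everywhere.  Therefore $\mu=\iota_*\pi_*\mu=\nu_Y$.

Every ergodic measure is concentrated on some $\pi^{-1}(Y)$.  Every orbit closure
lies in some $\pi^{-1}(Y)$ and contains $\Om_Y$, by Proposition \ref{min2}.  This
gives (b), (c), and (d).
\end{proof}

\begin{proposition}\label{meas2}
If (a) fails, then so do (b), (c), and (d).
\end{proposition}

\begin{proof}
Let $C$ be a closed set violating (a), and let $Y$ be the class of $\St^o(C)$.  The
mapping $x\mapsto\St(xC)$ is equivariant.  It is Borel, since the condition
$g\in\St(xC)$ is closed in $x$.  As $G$ acts ergodically on $(\hG,\la)$, the image
$\mu$ of $\la$ is ergodic.  By Lemma \ref{branch4}(ii), $\mu$ is concentrated on
$\pi^{-1}(Y)$, and $\St(xC)$ is tame only if $xC$ is typical.  So $\mu\ne\nu_Y$,
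and (b) fails.

The supports of $\mu$ and $\nu_Y$ both contain $\Om_Y$.  They cannot be distinct
minimal sets, so (d) fails.  Finally, the support of an ergodic measure is an orbit
closure, and so is $\Om_Y$.  Under (c) the set $\Om_Y$ would carry an invariant
measure, and that measure would equal both $\mu$ and $\nu_Y$.
\end{proof}

\begin{proposition}\label{meas3}
If (a) holds, then every invariant measure on $\Sub(G)$ is co-sofic.
\end{proposition}

\begin{proof}
Co-sofic measures form a closed convex set, so it is enough to consider the ergodic
measures $\nu_Y$.  Take $L\in Y$.  For each $x\in\hG$ the groups $x_nL_nx_n^{-1}$
increase to $x\cdot L$.  Hence $\nu_Y$ is the limit of the uniform measures on the
conjugacy classes of the groups $L_n$.

It remains to treat the uniform measure on the conjugacy class of an almost normal
subgroup $N$.  The set $V=\Fix(N)$ is clopen, and $N\times D_n(V)$ contains $D_n$
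for large $n$, by Lemma \ref{branch3}.  By a theorem of Mal'cev, every subgroup of
a virtually polycyclic group is an intersection of subgroups of finite index (see
\cite{S}).  So $N\times D_n(V)$ is an intersection of subgroups of finite index in
$G$.  The groups $D_n(V)$ have trivial intersection, so the same is true of $N$.
Thus the groups $NK_j$ decrease to $N$.  Let $g_1,\dots,g_r$ represent the left
cosets of the normalizer of $N$.  The average of the point masses at
$g_iNK_jg_i^{-1}$, $1\le i\le r$, is invariant and tends to the required measure as
$j\to\infty$.
\end{proof}

For $H\in\Sub(G)$, write $\nu_H=\nu_Y$, where $Y$ is the class of $H^o$.

\begin{proposition}\label{meas4}
Suppose that (a) holds and $\Phi_1,\Phi_2,\dots$ is a left F\o lner sequence in
$G$.  Then for any continuous function $f$ on $\Sub(G)$,
$$
\frac1{|\Phi_j|}\sum_{g\in\Phi_j}f(gHg^{-1})\to\int f\,d\nu_H
\quad\text{uniformly in }H\in\Sub(G).
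$$
\end{proposition}

\begin{proof}
By (b) and the ergodic decomposition, $\mu=\iota_*\pi_*\mu$ for every invariant
measure $\mu$.  So $\pi_*$ is a continuous bijection between the compact spaces of
invariant measures on $\Sub(G)$ and on $\Tame(G)$, hence a homeomorphism.  The
measure $\pi_*\nu_H$ is the image of $\la$ under $x\mapsto x\cdot\pi(H)$ and depends
continuously on $H$.  Therefore the invariant function $\bar f(H)=\int f\,d\nu_H$
is continuous.  The integral of $f-\bar f$ vanishes for all ergodic measures, hence
for all invariant ones.  If the averages of $f-\bar f$ did not tend to zero
uniformly, a weak limit of the corresponding averages of point masses would be an
invariant measure with nonzero integral.
\end{proof}

\section{Typical sets}\label{typ}

A closed set fails to be typical exactly when, for some $g\in G$, it is contained
in $F=\Fix(g)$ and meets the boundary $\partial F$.  So (a) means that for each $g$
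and each closed $C$,
\begin{equation}\label{null}
\la\{x\in\hG\mid xC\subset F,\ xC\cap\partial F\ne\emptyset\}=0.
\end{equation}

\begin{lemma}\label{typ1}
If $\partial F$ is countable, then (\ref{null}) holds.
\end{lemma}

\begin{proof}
Fix $\xi\in\partial F$, and let $B=\{x\mid\xi\in xC\}$.  Since $\hK_j\xi$ is a
neighborhood of $\xi$, there is $y_j\in\hK_j$ with $y_j\xi\notin F$.  If $x\in B$
and $xC\subset F$, then $y_j\xi\notin xC$, that is, $x\in B\setminus y_jB$.
Translation is continuous in $L^1(\hG)$, so $\la(B\setminus y_jB)\to0$.  Hence such
$x$ form a null set.  Now take the union over $\xi\in\partial F$.
\end{proof}

Suppose now that $\cT$ is the tree of words in an alphabet of $d$ letters.  The
{\em section\/} $g|_w$ of an automorphism $g$ is defined by
$g(w\xi)=g(w)\,g|_w(\xi)$.  It satisfies $(gh)|_w=g|_{h(w)}h|_w$.  We denote by
$w*h$ the automorphism that takes $w\xi$ to $w\,h(\xi)$ and is trivial outside
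$[w]$.  Let $m$ be the uniform measure on $\dT$.

Consider the automorphisms that have a trivial section at some prefix of $\xi$ for
all but countably many $\xi\in\dT$.  They form a group, and Lemma \ref{typ1}
applies to each of them.  This group contains all bounded automata, in particular
the generators of the Grigorchuk, Gupta--Sidki, and Basilica groups.

An automorphism is {\em finite-state\/} if it has finitely many distinct sections.
The group $G$ is {\em self-replicating\/} if it is closed under taking sections and
$g\mapsto g|_w$ maps the stabilizer of each word $w$ onto $G$.  When $C$ is a single
point, the density argument below is that of Gr\"oger and Lukina \cite{GL}.

\begin{lemma}\label{typ2}
If $G$ is a self-replicating branch group and $g$ is finite-state, then
(\ref{null}) holds.
\end{lemma}

\begin{proof}
We may replace $\hG$ by its image $\oG$, the closure of $G$ in $\Aut(\cT)$.  Let
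$S_n$ be the stabilizer of the level $n$ in $\oG$.  For a letter $v$, the sections
at $v$ of elements of $R(v)$ form a subgroup of finite index in $G$, because $G$ is
branch and self-replicating.  The closure of this subgroup is open in $\oG$.  So
there is $k$ such that $v*S_k\subset\oG$ for all letters $v$.  Then
$v*S_k\subset S_k$, and by induction $w*S_k\subset S_{|w|}$ for all words $w$.  The
orbits of $S_k$ are unions of cylinders of some level $r$.  It follows that for any
$\xi$ and $n$ the orbit $S_n\xi$ contains the cylinder of level $n+r$ around $\xi$.
This orbit is contained in a cylinder of level $n$.

Choose $s$ so that each nontrivial section of $g$ moves a word of length $s$.  If
$\xi\in\partial F$, then $g$ fixes every prefix of $\xi$ and has a nontrivial
section there.  Hence
$$
m(S_n\xi\setminus F)\ge d^{-n-r-s}\ge d^{-r-s}\,m(S_n\xi).
$$
Let $B=\{x\in\oG\mid xC\subset F\}$, and suppose $x\in B$ and
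$\xi\in xC\cap\partial F$.  For a Haar random $y\in S_n$, the point $y\xi$ is
uniformly distributed in $S_n\xi$, and $yx\notin B$ whenever $y\xi\notin F$.  So
the relative measure of $B$ in $S_nx$ is at most $1-d^{-r-s}$ for all $n$.  On the
other hand, by the martingale convergence theorem this relative measure tends to
$1$ for almost all $x\in B$.
\end{proof}

We do not know whether self-replication can be omitted from Lemma \ref{typ2}.

\section{A counterexample}\label{counter}

In this section the alphabet is $\{1,2,3,4,5\}$, and $A$ is the alternating group
acting on the first letter of words.  We combine P.~Neumann's construction of
perfect branch groups \cite{N} with automorphisms whose fixed point sets have
boundary of positive measure, as in \cite{GL}.

\begin{lemma}\label{counter1}
Let $\tau$ be a homomorphism of a perfect group $\Gamma$ to $\Aut(\cT)$, $u$ be a
word, and $i\in\{1,4\}$.  Let $Q\subset\Aut(\cT)$ be a group containing $u*A$.
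Suppose that for each $\ga\in\Gamma$ some $q\in Q$ fixes the level $|u|+1$ and
satisfies $q|_{ui}=\tau(\ga)$, $q|_{u2}=q|_{u3}=1$.  Then $Q$ contains
$ui*\tau(\Gamma)$.
\end{lemma}

\begin{proof}
For $j\in\{2,3\}$ let $p=u*\sigma$, where $\sigma$ is the $3$-cycle on $\{i,2,3\}$
taking $i$ to $j$.  Then $Q$ contains
$$
e_j(\ga)=qpq^{-1}p^{-1}=\bigl(ui*\tau(\ga)\bigr)\bigl(uj*\tau(\ga)^{-1}\bigr).
$$
We have $[e_2(\ga),e_3(\delta)]=ui*\tau([\ga,\delta])$, and commutators generate
$\Gamma$.
\end{proof}

For $a\in A$ let $\tilde a$ be the automorphism that fixes the first level and has
sections $(\tilde a,1,1,a,1)$ there.  These automorphisms form a copy $\tilde A$ of
$A$.  The group $P=\langle A,\tilde A\rangle$ is finitely generated, perfect, and
closed under taking sections.  By Lemma \ref{counter1} it contains $1*\tilde A$ and
$4*A$.  Conjugating by $A$ and iterating, we get $w*P\subset P$ for all words $w$.
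In particular, $P$ contains the group $W$ generated by all $w*A$.  The group $W$
consists of the automorphisms that induce an even permutation at every vertex, and
the trivial one at all but finitely many vertices.

For $k\ge1$ define a homomorphism $\rho_k:P\to W$ by
$$
\rho_k(\ga)(w_1\dots w_k\xi)=\ga(w_1)\dots\ga(w_k)\xi,
\qquad |w_1|=\dots=|w_k|=k.
$$
Call the words $1^{k-1}2$, $1^{k-1}3$, $1^{k-1}4$, $k\ge1$, {\em special}.  We
define a homomorphism $t_k:P\to\Aut(\cT)$ as follows.  Cut an infinite word into
blocks of lengths $k,k+1,k+2,\dots$.  If the first special block is $1^{j-1}4$,
then $t_k(\ga)$ applies $\rho_j(\ga)$ to the part of the word after that block.  All
other infinite words are fixed.  Thus $t_k(\ga)$ fixes the level $k$.  Its sections
there are $1,1,\rho_k(\ga)$ at the three special words and $t_{k+1}(\ga)$ elsewhere.
The homomorphism $t_k$ is injective, since $\ga\ne1$ implies $\rho_j(\ga)\ne1$ for
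large $j$.

Let $G_k=\langle P,t_k(P)\rangle$, $G=G_1$, and $n_k=1+2+\dots+(k-1)$.

\begin{lemma}\label{counter2}
The stabilizer of the level $n_k$ in $G$ is the product of the groups $w*G_k$,
$|w|=n_k$.  The group $G$ is finitely generated, branch, and just infinite.
\end{lemma}

\begin{proof}
Lemma \ref{counter1} with $u=1^{k-1}$ and $i=1$ shows that $G_k$ contains
$1^k*t_{k+1}(P)$, hence $1^k*G_{k+1}$.  Conjugating by $W$, we obtain
$w*G_{k+1}\subset G_k$ for all $w$ of length $k$.  Conversely, all sections of
elements of $G_k$ on the level $k$ lie in $G_{k+1}$, as this is true for the
generators.  The first statement follows by induction.  So the finitely generated
group $G$ is branch.  The groups $G_k$ are perfect, so $D_{n_k}$ has finite index.
Every nontrivial normal subgroup contains some $D_{n_k}$, so $G$ is just infinite.
\end{proof}

From now on infinite words are cut into blocks of lengths $1,2,3,\dots$, and
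$\xi^{(k)}$ is the prefix of $\xi$ of length $n_k$.  Let $E$ be the set of infinite
words with finitely many special blocks and infinitely many letters other than $1$.
The $k$th block is special with probability $3\cdot5^{-k}$.  So $m(E)=1$, and the
set $E_0\subset E$ of words with no special block has positive measure.

\begin{lemma}\label{counter3}
The set $E$ is $G$-invariant.  For $g\in G$ and $\xi\in E$ there is a unique
$c(g,\xi)\in P$ such that $g|_{\xi^{(k)}}=t_k(c(g,\xi))$ for all large $k$.  It
satisfies $c(gh,\xi)=c(g,h\xi)\,c(h,\xi)$.  The homomorphism
$c(\cdot,\xi):\St(\xi)\to P$ is onto, and its kernel is $\St^o(\xi)$.
\end{lemma}

\begin{proof}
If $\xi\in E_0$, then $t_1(\ga)$ fixes $\xi$, and $c(t_1(\ga),\xi)=\ga$.  In all
other cases an element of $A\cup\tilde A\cup t_1(P)$ has a trivial section at a long
prefix of $\xi\in E$.  Then it changes finitely many letters of $\xi$, and $c=1$.
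The formula for sections of a product extends the invariance of $E$ and the
existence of $c$ to all of $G$, and gives the stated identity.  Uniqueness and the
description of the kernel follow from the injectivity of $t_k$.  Finally, for large
$k$ the element $\xi^{(k)}*t_k(\ga)$ of $G$ fixes $\xi$ and is mapped to $\ga$.
\end{proof}

For $\xi\in E$ and $\La\in\Sub(P)$ let
$$
H(\xi,\La)=\{g\in\St(\xi)\mid c(g,\xi)\in\La\}.
$$
This group lies between $\St^o(\xi)$ and $\St(\xi)$, so
$\pi(H(\xi,\La))=\St^o(\xi)$ by Lemma \ref{branch4}.  It determines $\xi$, and
then $\La$.  Thus $(\xi,\La)\mapsto H(\xi,\La)$ is a Borel injection into
$\pi^{-1}(Y)$, where $Y=\{\St^o(\xi)\mid\xi\in\dT\}$.  By Lemma \ref{counter3}, it
is equivariant for the action
$$
g(\xi,\La)=\bigl(g\xi,\ c(g,\xi)\La\,c(g,\xi)^{-1}\bigr)
$$
of $G$ on $E\times\Sub(P)$.  This action preserves $m\times\theta$ for every
$P$-invariant measure $\theta$ on $\Sub(P)$.

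By Section \ref{min}, typical points are dense in $\dT$, and the minimal set in the
closure of $\{\St(\xi)\mid\xi\in\dT\}$ is $\Om_Y$, the closure of the set of
stabilizers of typical points.  We write $\St_P(C)$ for the pointwise stabilizer of
$C$ in $P$.

\begin{lemma}\label{counter4}
$H(\xi,\St_P(C))\in\Om_Y$ for every $\xi\in E$ and every nonempty closed
$C\subset\dT$.
\end{lemma}

\begin{proof}
Let $\zeta_1,\zeta_2,\dots$ be a dense sequence in $C$, and let $z_k$ be the
concatenation of the prefixes of length $k$ of $\zeta_1,\dots,\zeta_k$.  Choose a
typical point $\eta_k$ that begins with $\xi^{(k)}1^{k-1}4z_k$.  Then
$\eta_k\to\xi$.  If $g\in G$ moves $\xi$, it moves $\eta_k$ for large $k$.  Suppose
$g$ fixes $\xi$, and let $\ga=c(g,\xi)$.  For large $k$, the element $g$ fixes
$\eta_k$ if and only if $\rho_k(\ga)$ fixes $z_k$.  If $\ga\in\St_P(C)$, the latter
holds for all $k$.  Otherwise it fails for all large $k$.  Hence
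$\St(\eta_k)\to H(\xi,\St_P(C))$.
\end{proof}

\begin{proofof}{Theorem \ref{main3}}
For a closed set $C$, let $\kappa(C)$ be the sequence whose $n$th term is the number
of cylinders of level $n$ meeting $C$.  Infinite products of the sets $\{1\}$ and
$\{1,2\}$ give a continuum of such sequences.  Given $C\ne\emptyset$, let $\theta_C$
be the distribution of $\St_P(xC)$, where $x$ is a Haar random element of the
closure of $P$.  Since $w*A$ has no fixed point in $[w]$, we have
$\Fix(\St_P(xC))=xC$.  So the invariant Borel set
$$
\{(\xi,\La)\mid H(\xi,\La)\in\Om_Y,\ \kappa(\Fix(\La))=\kappa(C)\}
$$
has full measure for $m\times\theta_C$, by Lemma \ref{counter4}.  It therefore
carries an ergodic measure.  For different values of $\kappa(C)$ these sets are
disjoint, and their images under the Borel injection $H$ are disjoint Borel subsets
of $\Om_Y$ (see \cite{K}).  This proves (i).

Let $\sigma\in A$ be a $5$-cycle.  No $\rho_j(\sigma)$ has a fixed point in $\dT$, so
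a point fixed by $t_1(\sigma)$ is fixed by all of $t_1(P)$.  Hence the open set
$$
O=\{H\in\Sub(G)\mid t_1(\sigma)\in H,\ t_1(P)\not\subset H\}
$$
is disjoint from $\Om_Y$.  Let $\La$ consist of the elements of $P$ that act on the
first level as powers of $\sigma$.  This is a proper subgroup of finite index.  Let
$\theta$ be the uniform measure on its conjugacy class.  For $\xi\in E_0$ we have
$H(\xi,\La)\cap t_1(P)=t_1(\La)$, so that $H(\xi,\La)\in O$.  Thus the image of
$m\times\theta$ is an invariant measure on $\pi^{-1}(Y)$ giving positive mass to
$O$.  Some ergodic component has the same properties.  Its support is not minimal,
since $\Om_Y$ is the only minimal subset of $\pi^{-1}(Y)$.
\end{proofof}

\section{The Grigorchuk group}\label{grig}

The group $\cG$ acts on the binary tree and is generated by the automorphism $a$
that changes the first letter, together with $b=(a,c)$, $c=(a,d)$, and $d=(1,b)$.
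It is an amenable, just infinite branch group, and each of its subgroups of finite
index contains a level stabilizer (see \cite{G}).  The fact that $\cG$ is just
infinite makes its tame subgroups explicit.

\begin{lemma}\label{grig1}
The description of tame subgroups in Theorem \ref{main1}(iv) is valid in every
finitely generated just infinite branch group.
\end{lemma}

\begin{proof}
Let $L$ be tame, and let $[v_i]$ be the maximal cylinders such that
$R(v_i)'\subset L$.  They are disjoint.  They cover $\dT\setminus\Fix(L)$, as $L$ is
saturated.  An element of $L$ belongs to some $L_n$, so it is supported in
$\dT\setminus\Fix(L_n)$.  This set is compact by Lemma \ref{branch3}, hence covered
by finitely many of the $[v_i]$.

Conversely, given $L$ and a family as in the statement, let $U$ be a finite union of
the cylinders $[v_i]$.  The group $L\cap R(U)$ contains $D_n(U)$ for large $n$ and
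commutes with $D_n(\dT\setminus U)$.  So it is normalized by $D_n$, which has finite
index.  Thus $L$ is a union of almost normal subgroups, that is, $L$ is tame.
\end{proof}

\begin{proofof}{Theorem \ref{main2}}
The group is admissible by Lemma \ref{branch1}.  The orbit closure of $H$ lies in
$\pi^{-1}(Y)$, where $Y$ is the class of $H^o$, and these sets are disjoint for
distinct classes.  So (i) follows from Lemmas \ref{tame1} and \ref{min1} and
Proposition \ref{min2}.  Statement (ii) combines Propositions \ref{meas1} and
\ref{meas2}.  Statement (iii) follows from Lemmas \ref{typ1} and \ref{typ2}, and
(iv) is Proposition \ref{meas3}.
\end{proofof}

\begin{proofof}{Theorem \ref{main1}}
Each generator of $\cG$ has a trivial section at some prefix of every infinite word
other than $1^\infty$.  So condition (a) holds, by Lemma \ref{typ1} and the remarks
after it.  Statements (i) and (iii) now follow from Theorem \ref{main2}(i) and
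Propositions \ref{min2} and \ref{meas1}.  Since $(H^o)_n=H_n$, the groups $H^o$ and
$L^o$ are in the same class exactly when $H_n$ is conjugate to $L_n$ for all $n$.
This gives (ii).  Statement (iv) is Lemma \ref{grig1}, and (v) is Proposition
\ref{meas4}.
\end{proofof}

For the class $Y=\{\St^o(\xi)\mid\xi\in\dT\}$, Lemma \ref{branch4} identifies $Y$
with $\dT$.  By \cite{V}, the set $Y_0$ is then the complement of the orbit of
$1^\infty$, we have $\Om_Y=\Om$, and each fiber over that orbit has three points.
For a general class we do not determine the fibers over the null set
$Y\setminus Y_0$.

\end{document}
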